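# The optimal Berry–Esseen bound, in total variation, for the Euclidean minimal spanning tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the length of the minimal spanning tree on $n$ random points in $[0,1]^d$ is within $Cn^{-1/2}$ of a normal law in total variation, for every $d\ge2$. This holds for fixed and Poisson sample sizes, for all power weights, and for all densities bounded above and below. We show that the rate cannot be improved. The best previous bound for $d\ge3$ was a power of $1/\log n$, in the weaker Kolmogorov distance. The method also removes the logarithmic loss from the total variation bounds of Cong and Xia for stabilizing statistics.

## 1. Introduction

For a random variable $F$, let $Z_F$ be a normal variable with the same mean and variance. Write $d_K\le d_{TV}$ for the Kolmogorov and total variation distances.

Fix $d\ge2$ and $\alpha>0$. For a finite set $A\subset\mathbb R^d$, let
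$$L(A)=\min_T\sum_{e\in T}|e|^\alpha ,$$
where $T$ ranges over the spanning trees of $A$. Let $X_1,X_2,\dots$ be i.i.d. points in $[0,1]^d$ with a density between $1/\kappa$ and $\kappa$, and put $\mathcal X_m=\{X_1,\dots,X_m\}$. We study
$$L_n=L(\mathcal X_n),\qquad P_n=L(\mathcal X_N),$$
where $N$ is an independent Poisson variable of mean $n$. In $P_n$, the parameter $n$ is real.

### Previous results

Kesten and Lee [7] proved the central limit theorem for uniform points. Alexander [1] proved it for planar Poisson input, and Lee [11] treated non-uniform points. Kesten and Lee raised the problem of finding an error estimate.

Chatterjee and Sen [5] obtained the first one. For uniform Poisson input and $\alpha=1$, they proved
$$d_K(P_n,Z_{P_n})\le\begin{cases}Cn^{-c}\ \text{ for some }c>0,&d=2,\\ C_p(\log n)^{-d/(4p)}\ \text{ for every }p>1,&d\ge3.\end{cases}$$
They remarked that "the question of optimal error bounds is probably very difficult". Bounds of the same type were obtained in [8, 13]. I know of no better bound.

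For statistics with rapidly decaying dependence, the rate $n^{-1/2}$ in $d_K$ is known [9, 10, 16]. In total variation, Cong and Xia [6] proved the rate $n^{-1/2}(\log n)^{5d/2}$ under exponential stabilization and a non-singularity condition, and a slower rate under polynomial stabilization. These theories have not reached the minimal spanning tree, whose range of dependence is governed by near-critical percolation.

### New results

**Theorem 1.** There is $C=C(d,\alpha,\kappa)$ such that, for all $n\ge1$,
$$d_{TV}(L_n,Z_{L_n})\le Cn^{-1/2},\qquad d_{TV}(P_n,Z_{P_n})\le Cn^{-1/2}.$$

**Theorem 2.** For $\alpha=1$, uniform points and every $d\ge2$,
$$\limsup_{n\to\infty}\sqrt n\,d_K(L_n,Z_{L_n})+\limsup_{n\to\infty}\sqrt n\,d_K(P_n,Z_{P_n})>0 .$$

Thus the rate in Theorem 1 cannot be improved in any dimension, even in $d_K$. Theorem 2 shows that at least one of the two models attains the rate. It does not say which.

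Theorem 3, stated in Section 7, gives the total variation rate $n^{-1/2}$ in the setting of Cong and Xia. It assumes polynomial stabilization of sufficiently high order and a moment of order greater than three.

### Method

We use no percolation estimates. The proof has three steps.

1. For smooth test functions, normal approximation at the optimal rate needs only weighted *first* moments of second differences (Lemma 1).
2. Inserting a point changes boundedly many tree edges, although they may be far away. Hence the cost of the insertion has a controlled gradient, in $\ell^1$, with respect to the other points. A local $L^1$ Poincaré inequality converts this into the required bound on second differences (Proposition 5). This is the main step.
3. We split off conditionally independent local contributions and apply Step 1 to the *remainder*. The part split off acts as Gaussian noise, which turns indicator functions into smooth test functions with no loss in rate (Lemma 2).

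Step 1 combines the martingale Lindeberg method (see [3]) with resampling differences as in [4]. Conditionally independent local pieces were used for smoothing in [6, 12]. The description of an insertion and the use of blocking configurations go back to [7].

## 2. Two general lemmas

In this section $X_1,X_2,\dots$ are finitely or countably many independent random elements, with independent copies $X_i'$. Let $\mathcal F_i=\sigma(X_1,\dots,X_i)$. For a function $F$ of the $X_i$, let $F^{(i)}$ be obtained by replacing $X_i$ with $X_i'$. Put
$$\Delta_iF=F-F^{(i)},\qquad \delta_i=\mathbb E[\Delta_iF\mid\mathcal F_i],\qquad b_i=\mathbb E\big[|\Delta_iF|\ \big|\ \mathcal F_i\big].$$
The $\delta_i$ are the martingale differences of $F$, and $|\delta_i|\le b_i$. Integrating out $X_i$ gives $\mathbb E[\delta_iG^{(i)}]=0$ for any other function $G$. Hence
$$\operatorname{Cov}(F,G)=\sum_i\mathbb E[\delta_i\,\Delta_iG].\tag{1}$$
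In particular $\operatorname{Var}F\le\sum_i\mathbb E(\Delta_iF)^2$, a form of the Efron–Stein inequality. Define
$$\zeta(F)=\sup\big\{|\mathbb E\phi(F)-\mathbb E\phi(Z_F)|:\ \phi\in C^3,\ \|\phi'''\|_\infty\le1\big\}.$$

**Lemma 1.** If $F\in L^3$, then
$$\zeta(F)\le\sum_j\mathbb E|\Delta_jF|^3+\sum_{i<j}\mathbb E\big[b_i\,(b_j+b_j^{(i)})\,|\Delta_i\Delta_jF|\big].$$

*Proof.* Let $F_j=\mathbb E[F\mid\mathcal F_j]$. Since $F_k\to F$ in $L^3$, it suffices to bound $\zeta(F_k)$. Take independent centred normal variables $Z_j$ with variances $\mathbb E\delta_j^2$, and set $\phi_j(t)=\mathbb E\phi(t+Z_{j+1}+\dots+Z_k)$. Then
$$\mathbb E\phi(F_k)-\mathbb E\phi(Z_{F_k})=\sum_{j\le k}\mathbb E\big[\phi_j(F_{j-1}+\delta_j)-\phi_j(F_{j-1}+Z_j)\big].$$
Expand the $j$th term around $F_{j-1}$. The first-order terms have mean zero. The remainders contribute at most $\frac16(\mathbb E|\delta_j|^3+\mathbb E|Z_j|^3)\le\mathbb E|\Delta_jF|^3$. The second-order terms contribute $\frac12\operatorname{Cov}(\phi_j''(F_{j-1}),\delta_j^2)$.

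As $\phi_j''$ is 1-Lipschitz, Jensen's inequality gives $|\mathbb E[\Delta_i\phi_j''(F_{j-1})\mid\mathcal F_i]|\le b_i$. By (1), the covariance is at most
$$\sum_{i<j}\mathbb E\big[b_i|\Delta_i(\delta_j^2)|\big]\le\sum_{i<j}\mathbb E\big[b_i(b_j+b_j^{(i)})|\Delta_i\delta_j|\big]$$
in absolute value. Finally, $\Delta_i\delta_j=\mathbb E[\Delta_i\Delta_jF\mid\mathcal F_j,X_i']$, and the other factors are measurable with respect to this conditioning. ∎

Below, $Z$ is a standard normal variable independent of everything else. We use the standard inequality
$$d_{TV}(\mu+\sqrt v Z,\ \mu'+\sqrt{v'}Z)\le|\mu-\mu'|/\sqrt{v'}+2|v-v'|/v'.\tag{2}$$
For a Borel set $E$, the function $t\mapsto\mathbb P(t+\sqrt vZ\in E)$ has third derivative bounded by $Cv^{-3/2}$. Therefore
$$d_{TV}(H+\sqrt vZ,\ Z_H+\sqrt vZ)\le C\zeta(H)v^{-3/2}.\tag{3}$$

We also use Theorem 1.1 of Bobkov, Chistyakov and Götze [2]. Let $U_u$ be finitely many independent centred variables with total variance $V$. If each has relative entropy at most $D$ with respect to the normal law of the same mean and variance, then
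$$d_{TV}\Big(\sum_uU_u,\ \sqrt VZ\Big)\le C_D\,V^{-3/2}\sum_u\mathbb E|U_u|^3.\tag{4}$$
If $|U_u|\le B$ and $U_u$ has a density bounded by $B$, one may take $D=\log B+\frac12\log(2\pi eB^2)$.

**Lemma 2.** Let $F=H+\sum_{u\in J}U_u$, where $H\in L^3$ and the finite set $J$ are measurable with respect to a $\sigma$-field $\mathcal G$. Suppose that, given $\mathcal G$, the $U_u$ are independent, centred, bounded by $B$, and have densities bounded by $B$. Put $V=\sum_{u\in J}\mathbb E[U_u^2\mid\mathcal G]$, and assume
$$\mathbb EV\ge cn,\qquad\operatorname{Var}V\le Cn,\qquad\zeta(H)\le Cn .$$
Then $\operatorname{Var}F\ge cn$ and $d_{TV}(F,Z_F)\le C'n^{-1/2}$, where $C'$ depends only on $B,c,C$.

*Proof.* Let $v=\mathbb EV$. Then $\mathbb EF=\mathbb EH$ and $\operatorname{Var}F=\operatorname{Var}H+v$. By Chebyshev's inequality, $\mathbb P(V<v/2)=O(1/n)$. Applying (4) conditionally on $\mathcal G$ gives $d_{TV}(F,H+\sqrt VZ)=O(n^{-1/2})$. By (2), replacing $V$ with $v$ costs at most $2\mathbb E|V-v|/v=O(n^{-1/2})$. Now apply (3). ∎

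## 3. Geometry of the tree

In Sections 3–6, the constants $c,C>0$ depend only on $d,\alpha,\kappa$, and $n$ is large. We rescale space so that the points lie in $Q=[0,n^{1/d}]^d$. Their density $f$ then satisfies $1/(\kappa n)\le f\le\kappa/n$. Write
$$A+x=A\cup\{x\},\qquad A-x=A\setminus\{x\},\qquad D_xL(A)=L(A+x)-L(A).$$

A finite set is *generic* if its interpoint distances are distinct. All configurations below are generic almost surely. A generic set $A$ has a unique minimal spanning tree $T(A)$. We use three classical facts.

- $T(A)$ minimizes $\sum_{e\in T}\psi(|e|)$ for every nondecreasing $\psi$.
- An edge $ab$ belongs to $T(A)$ exactly when no path in $A$ from $a$ to $b$ has all its edges shorter than $|a-b|$. If $ab\notin T(A)$, the tree path is such a path.
- Adjacent tree edges meet at an angle of at least $\pi/3$, so all degrees are at most $C$.

For $x\in Q$, consider the open balls that have centre in $Q$, have $x$ on their boundary, and contain at most $k$ points of $A$. Let $\rho_k(x,A)$ be the supremum of their diameters. It is nonincreasing in $A$.

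If $\rho_k(x,A)>t$, then one of at most $C$ deterministic balls of radius $t/4$ centred in $Q$ contains at most $k$ points of $A$. Each of these balls has $f$-measure at least $ct^d/n$, since we may assume $t\le2\operatorname{diam}Q$. So, if $A$ consists of at least $n/6$ sample points with prescribed labels, the binomial tail bound gives
$$\mathbb P(\rho_k(x,A)\ge t)\le C2^ke^{-ct^d}.\tag{5}$$

**Lemma 3.** Let $A\ne\emptyset$, and let $A+x\subset Q$ be generic. Every edge of $T(A+x)\setminus T(A)$ is incident to $x$. The two trees differ in at most $C$ edges, each of length at most $2\rho_0(x,A)$. In particular, $|D_xL(A)|\le C\rho_0(x,A)^\alpha$.

*Proof.* The first assertion follows from the path criterion. If $x$ has degree $k$, then $k$ edges are added and $k-1$ are removed, and $k\le C$.

The open ball having an added edge as a diameter contains no point of $A$. So added edges have length at most $\rho_0(x,A)$.

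If $ab$ is removed, the path from $a$ to $b$ in $T(A+x)$ has shorter edges and contains a segment $a',x,b'$. Replacing this segment by $a'b'$ gives a path in $A$. Since $ab\in T(A)$, we get $|a-b|\le|a'-b'|\le2\rho_0(x,A)$. ∎

For $y\in Q$ and $0<R\le n^{1/d}$, put
$$Q(y,R)=\{z\in Q:\|z-y\|_\infty<R\},\qquad\Sigma=\{z\in Q:\|z-y\|_\infty=R/2\}.$$
A *$(y,R)$-shield* is a finite subset of $Q$ within Euclidean Hausdorff distance $R/10$ of $\Sigma$.

**Lemma 4.**

(a) There is $M=M(d)$ such that $M$ independent uniform points of $Q(y,R)$ form a $(y,R)$-shield with probability at least $c$.

(b) Suppose $A\subset Q$ and $S=A\cap Q(y,R)$ is a $(y,R)$-shield. Let $z\in Q$ satisfy $|z-y|\le R/10$, with $A+z$ generic. Then $T(A+z)$ consists of $T(A)$ and the edge from $z$ to its nearest point of $S$.

*Proof.* (a) Choose an $R/20$-net $p_1,\dots,p_M$ of $\Sigma$, allowing repetitions. It suffices that the $i$th point lie within $R/20$ of $p_i$ for each $i$. Each of these balls meets $Q(y,R)$ in volume at least $cR^d$.

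(b) We first check that $\Sigma$ is connected. After reflections, assume $y_i\le n^{1/d}/2$ for all $i$. The set $\Sigma$ is a union of convex faces, on which the $i$th coordinate equals $y_i\pm R/2$. All the plus faces contain $y+(R/2)(1,\dots,1)$. Each nonempty minus face meets the plus face of any other coordinate, and there is another coordinate because $d\ge2$.

It follows that $S$ is connected by steps of length at most $R/5$. On the other hand, $\tau:=\operatorname{dist}(z,S)\ge3R/10$.

Let $a\in A\setminus S$. The segment from $z$ to $a$ meets $\Sigma$ at a point $p$ with $|z-p|\ge2R/5$ and $|p-a|\ge R/2$. Since $\operatorname{dist}(p,S)\le R/10$, both $\tau$ and $\operatorname{dist}(a,S)$ are smaller than $|z-a|$.

Thus every $a\in A$, except the nearest point of $S$, is joined to $z$ by a path through $S$ whose edges are shorter than $|z-a|$. So $z$ is a leaf of $T(A+z)$. One edge is added, and hence none is removed. ∎

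## 4. The second-difference estimate

The essential content of the next proposition is that $\mathbb E|D_xD_YL|\le C/n$. The weight $w$ is included to absorb the factors $b_i$ in Lemma 1.

**Proposition 5.** Let $n/3\le m\le3n$, and let $I\subset\{1,\dots,m\}$ satisfy $n/6\le|I|\le n/4$. Put $\mathcal X_I=\{X_l:l\in I\}$ and $w(x')=1+\rho_0(x',\mathcal X_I)^\alpha$. Then, with $Y=X_{m+1}$,
$$\mathbb E\big[w(x')^2\,|D_xD_YL(\mathcal X_m)|\big]\le C/n\qquad\text{for all }x,x'\in Q.$$

*Proof.* **Step 1: one length scale.** For $s\in\{2^j:j\in\mathbb Z\}$, let
$$\psi_s(r)=\min(r,s)^\alpha-\min(r,s/2)^\alpha,\qquad L^s(A)=\min_T\sum_{e\in T}\psi_s(|e|).$$
The tree $T(A)$ attains all these minima, so $L=\sum_sL^s$. The function $\psi_s$ vanishes on $[0,s/2]$, is bounded by $s^\alpha$, and has Lipschitz constant at most $Cs^{\alpha-1}$. Hence $L^s$ is a Lipschitz function of the positions of the points.

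Let $K_r(A)$ be the number of components of the graph joining points at distance at most $r$. For nonempty $A$, exactly $K_r(A)-1$ tree edges are longer than $r$. Therefore
$$L^s(A)=\int_{s/2}^s(K_r(A)-1)\,\alpha r^{\alpha-1}\,dr.\tag{6}$$

Fix $s$ and put $G=D_xL^s$. We shall prove
$$\mathbb E\big[w(x')^2|D_YG(\mathcal X_m)|\big]\le\frac Cn\,s^\alpha(1+s^d)e^{-cs^d}.\tag{7}$$
Summing (7) over dyadic $s$ proves the proposition.

**Step 2: the gradient of $G$.** Near a generic configuration, $T(A)$ and $T(A+x)$ are constant as labelled trees, and their common edges cancel in $G(A)$. Let $\nabla_z$ denote the gradient in the position of $z\in A$, and let $\chi=\mathbf 1\{\rho_0(x,\mathcal X_m)\ge s/4\}$. By Lemma 3, almost surely,
$$|G(A)|+s\sum_{z\in A}|\nabla_zG(A)|\le Cs^\alpha\chi\qquad\text{for }A\in\{\mathcal X_m,\mathcal X_{m+1}\}.\tag{8}$$
Put $W=(1+\rho_M(x',\mathcal X_I)^\alpha)^2$, so that $W\ge w(x')^2$. By (5) and the Cauchy–Schwarz inequality,
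$$\mathbb E[W\chi]\le Ce^{-cs^d}.\tag{9}$$

The event $\|Y-x\|_\infty<4s$ is independent of $\mathcal X_m$ and has probability at most $Cs^d/n$. By (8) and (9), its contribution satisfies (7).

**Step 3: a local Poincaré inequality.** Fix $y\in Q$ with $\|y-x\|_\infty\ge4s$. This forces $4s\le n^{1/d}$.

For a configuration $A$, let $R$ be the minimum of $4s$ and the $(M+1)$th smallest of the distances $\|z-y\|_\infty$, $z\in A$. Put $\nu(y,A)=A\cap Q(y,R)$.

Take $A=\mathcal X_m$. The set $\nu=\nu(y,\mathcal X_m)$ has $k\le M$ points, and $k=M$ if $R<4s$. Condition on the labels of these points and on the positions of all the others, which form a nonempty set $A_0$. This determines $R$. The only remaining constraint on the $k$ points is that they lie in $Q(y,R)$. They are therefore conditionally independent, with density proportional to $f$ on that box. Their joint density is within a factor $\kappa^{2M}$ of the uniform one.

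On the box $Q(y,R)^k$, consider the Lipschitz function
$$u(\mathbf z)=D_yG(A_0\cup\mathbf z)=D_yL^s\big((A_0\cup\mathbf z)+x\big)-D_yL^s(A_0\cup\mathbf z).$$
We claim that $u$ vanishes on a subset of relative volume at least $c$. Note that $A_0+x$ lies outside $Q(y,R)$.

- If $R<4s$, let $\mathbf z$ be a shield. By Lemma 4(b), both terms equal $\psi_s(\operatorname{dist}(y,\mathbf z))$. Lemma 4(a) gives the volume bound.
- If $R=4s$, let all $k$ points be at distance greater than $s$ from $y$. These configurations have relative volume at least $8^{-dM}$. Inserting $y$ then increases $K_r$ by one for every $r\le s$, with or without $x$. By (6), the two terms are equal.

In particular, $u=0$ when $k=0$. For $k\ge1$, let $\mathbf z,\mathbf z'$ be independent and uniform in $Q(y,R)^k$. The sides of this box are at most $8s$. Changing one coordinate at a time gives
$$\mathbb E|u(\mathbf z)-u(\mathbf z')|\le Cs\sum_{l\le k}\mathbb E|\nabla_{z_l}u(\mathbf z)|.$$
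Restricting $\mathbf z'$ to the zero set of $u$, we obtain
$$\mathbb E|u|\le Cs\sum_{l\le k}\mathbb E|\nabla_{z_l}u|.$$
With a larger $C$, this also holds under the true conditional law.

Next,
$$\rho_0(x',\mathcal X_I)\le\rho_0(x',\mathcal X_I\setminus\nu)\le\rho_M(x',\mathcal X_I),$$
and the middle quantity is determined by the conditioning. We may therefore insert the weight and average:
$$\mathbb E\big[w(x')^2|D_yG(\mathcal X_m)|\big]\le Cs\,\mathbb E\Big[W\sum_{z\in\nu(y,\mathcal X_m)}\big(|\nabla_zG(\mathcal X_m)|+|\nabla_zG(\mathcal X_m+y)|\big)\Big].\tag{10}$$

**Step 4: integration over $y$.** Integrate the right side of (10) against $f(y)\,dy$ over all of $Q$.

If $z\in\nu(y,\mathcal X_m)$, then $\|y-z\|_\infty<4s$. By (8), the first gradient term contributes at most
$$Cs\,\frac{s^d}n\,\mathbb E\Big[W\sum_z|\nabla_zG(\mathcal X_m)|\Big]\le\frac Cn\,s^{\alpha+d}\,\mathbb E[W\chi].$$

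In the second term, identify $y$ with $X_{m+1}$. Exchanging $X_{m+1}$ with any $X_l$, $l\notin I$, preserves $W$ and the set $\mathcal X_{m+1}$. There are at least $n/12$ such labels. Averaging over them bounds the second term by
$$\frac{Cs}n\,\mathbb E\Big[W\sum_{z\in\mathcal X_{m+1}}|\nabla_zG(\mathcal X_{m+1})|\cdot\#\{y\in\mathcal X_{m+1}:z\in\nu(y,\mathcal X_{m+1}-y)\}\Big].$$

The count is at most $C$, by Stone's cone argument [15]. Cover $\mathbb R^d\setminus\{0\}$ by finitely many cones in each of which any two sup-norm unit vectors are at sup-distance less than 1. Within one cone, $\|b\|_\infty\le\|a\|_\infty$ implies $\|a-b\|_\infty<\|a\|_\infty$. Suppose one cone with apex $z$ contained $M+1$ of the counted points. The farthest of them would have $M$ points closer to it than $z$, a contradiction.

By (8), the second term thus contributes at most $Cn^{-1}s^\alpha\mathbb E[W\chi]$. With (9), this proves (7). ∎

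## 5. Proof of Theorem 1

### Fixed sample size

Let $n/2\le m\le2n$ and $F=L(\mathcal X_m)$. We verify the hypotheses of Lemma 2, uniformly in $m$.

**The decomposition.** Choose at least $cn$ disjoint cubes $Q(y_u,1)$ of side 2 inside $Q$. Call $u$ *active* if its cube contains exactly $M+1$ sample points, of which $M$ form a $(y_u,1)$-shield $S_u$ and the remaining one, $z_u$, lies within $1/10$ of $y_u$. The cube contains exactly $M+1$ points with probability at least $c$. By Lemma 4(a), $u$ is therefore active with probability at least $c$.

Let $J$ be the set of active indices. Let $\mathcal G$ record $J$, the labels of the $z_u$, and the positions of all other points. Given $\mathcal G$, the $z_u$ are independent, with densities proportional to $f$ on their balls. Repeated use of Lemma 4(b) gives
$$F=L\big(\mathcal X_m\setminus\{z_u:u\in J\}\big)+\sum_{u\in J}\operatorname{dist}(z_u,S_u)^\alpha.$$

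The variable $\operatorname{dist}(z_u,S_u)$ lies in $[3/10,C]$. Its conditional density is bounded by the sum of the densities of $|z_u-a|$, $a\in S_u$, and hence by $C$. So its $\alpha$th power is also bounded and has bounded conditional density.

For $u\in J$, let $U_u$ be this power minus its conditional mean. For $u\notin J$, let $U_u=0$. Put $U=\sum_uU_u$. Then $H=F-U$ is $\mathcal G$-measurable.

Both $U_u$ and $\mathbb E[U_u^2\mid\mathcal G]$ are bounded functions of the points in the $u$th cube. Thus $|\Delta_iU|+|\Delta_iV|\le C$, and $\operatorname{Var}V\le Cn$. The density bound gives $\mathbb E[U_u^2\mid\mathcal G]\ge c$ for $u\in J$, so $\mathbb EV\ge cn$.

**The bound on $\zeta(H)$.** By Lemma 3,
$$|\Delta_kF|+|\Delta_kH|\le C\big(1+\rho_0(X_k,\mathcal X_m-X_k)^\alpha+\rho_0(X_k',\mathcal X_m-X_k)^\alpha\big).\tag{11}$$
By (5), $\mathbb E|\Delta_kF|^3+\mathbb E|\Delta_kH|^3\le C$.

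Fix $i<j$. Define $w$ as in Proposition 5, with $I=\{l:l\le n/5\}\setminus\{i,j\}$. For $k\in\{i,j\}$, the quantity $b_k$, formed from either $F$ or $H$, satisfies
$$b_k\le C\Big(w(X_k)+\int wf\Big).\tag{12}$$
Indeed, if $k\le n/5$, then at least $n/6$ sample points are averaged out in $b_k$, so (5) and (11) give $b_k\le C$. If $k>n/5$, then $\mathcal X_I$ is $\mathcal F_k$-measurable, and (12) follows from (11) and the monotonicity of $\rho_0$.

For $k=j$, the right side of (12) does not involve $X_i$, so it also bounds $b_j^{(i)}$. Hence
$$b_i(b_j+b_j^{(i)})\le C\Big(w(X_i)^2+w(X_j)^2+\int w^2f\Big).$$

Now $\Delta_i\Delta_jF$ is a signed sum of the four terms
$$D_xD_yL(\mathcal X_m-X_i-X_j),\qquad x\in\{X_i,X_i'\},\quad y\in\{X_j,X_j'\}.$$
For the weight $w(X_i)^2$, condition on $X_i,X_i'$ and apply Proposition 5 with $x'=X_i$. For $w(X_j)^2$, exchange the roles of $i$ and $j$. For $\int w^2f$, integrate the proposition over $x'$. Each contribution is at most $C/n$.

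Also, $\Delta_i\Delta_jU$ is bounded. It vanishes unless one of $X_i,X_i'$ shares a cube with one of $X_j,X_j'$, which has probability at most $C/n$. Given these four points, the weights have bounded expectation by (5). Thus
$$\mathbb E\big[b_i(b_j+b_j^{(i)})|\Delta_i\Delta_jH|\big]\le C/n.$$

Lemma 1 gives $\zeta(H)\le Cn$. Lemma 2 and the Efron–Stein inequality now give
$$d_{TV}(F,Z_F)\le Cn^{-1/2},\qquad cn\le\operatorname{Var}F\le Cn.\tag{13}$$
Taking $m=n$ proves the first assertion of Theorem 1.

### Poisson sample size

Keep $Q$ fixed, and let $\mu_m$ and $v_m$ be the mean and variance of $L(\mathcal X_m)$. For $n/2\le m\le2n$,
$$|\mu_{m+1}-\mu_m|\le C,\qquad|\mu_{m+2}-2\mu_{m+1}+\mu_m|\le C/n,\qquad|v_{m+1}-v_m|\le C.\tag{14}$$
The first bound follows from Lemma 3 and (5). The second follows from Proposition 5.

For the third, put $D=D_{X_{m+1}}L(\mathcal X_m)$. Then $v_{m+1}-v_m=2\operatorname{Cov}(F,D)+\operatorname{Var}D$, and $\operatorname{Var}D\le C$. By (1), $|\operatorname{Cov}(F,D)|\le\sum_{i\le m}\mathbb E[b_i|\Delta_iD|]$. Each term is at most $C/n$, by (12) and Proposition 5 with $Y=X_{m+1}$.

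Set
$$a=\mu_{\lfloor n\rfloor+1}-\mu_{\lfloor n\rfloor},\qquad\bar v=\mathbb Ev_N,\qquad\xi=\frac{N-n}{\sqrt n},\qquad\varepsilon=\mu_N-\mathbb E\mu_N-a(N-n).$$
Let $\Omega=\{n/2\le N\le2n\}$. Since $L(\mathcal X_m)\le Cmn^{\alpha/d}$ for all $m$, the event $\Omega^c$ contributes $O(e^{-cn})$ to every moment used below. By (13) and (14), we have $|a|\le C$, $cn\le\bar v\le Cn$, and
$$|\varepsilon|\le C(1+\xi^2),\qquad|v_N-\bar v|\le C\sqrt n\,(1+|\xi|)\qquad\text{on }\Omega.\tag{15}$$
Consequently,
$$\sigma^2:=\operatorname{Var}L(\mathcal X_N)=\bar v+a^2n+O(\sqrt n).\tag{16}$$

Put $\Gamma=a(N-n)+\varepsilon+\sqrt{v_N}\,Z$. Consecutive variables in the list
$$L(\mathcal X_N)-\mathbb E\mu_N,\qquad\Gamma,\qquad a(N-n)+\sqrt{\bar v}\,Z,\qquad\sqrt{a^2n+\bar v}\;Z,\qquad\sigma Z$$
are within $O(n^{-1/2})$ in total variation:

- The first comparison is (13), applied conditionally on $N$.
- The second follows from (2) and (15).
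- The third follows from (3). Here $\zeta(aN)\le Cn$ by Lemma 1, since $N$ is a sum of $\lceil n\rceil$ i.i.d. Poisson variables.
- The fourth follows from (2) and (16).

This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

The idea is that Poissonization changes the third cumulant by an amount that scaling prevents from vanishing.

Let $\alpha=1$ and let the points be uniform. Suppose both Kolmogorov distances are $o(n^{-1/2})$. Conditioning on $N$ then gives
$$d_K(\Gamma,\sigma Z)=o(n^{-1/2}).\tag{17}$$

**Step 1: $\mathbb E\Gamma^3=o(n)$.** Consider the entire functions
$$\Psi_n(t)=\sqrt n\,\Big(\mathbb E\big[e^{it\Gamma/\sqrt n}\mathbf 1_\Omega\big]-e^{-t^2\sigma^2/(2n)}\Big).$$
Let $t$ range over a compact set $K\subset\mathbb C$. On $\Omega$ we have $|\xi|\le\sqrt n$, so (15) gives
$$\mathbb E\big[e^{it\Gamma/\sqrt n}\mid N\big]=\exp\Big(ita\xi-\frac{t^2\bar v}{2n}+\theta\Big),\qquad|\theta|\le C_K\frac{1+\xi^2}{\sqrt n}\le C_K(1+|\xi|).$$
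Each exponential moment of $\xi$ is bounded in $n$, and $\mathbb Ee^{ita\xi}=e^{-t^2a^2/2}+O(n^{-1/2})$. Together with (16), this shows that the $\Psi_n$ are uniformly bounded on $K$.

By (17), $\Psi_n$ is the Fourier transform of a signed measure whose distribution function tends to zero uniformly. Integration by parts gives $\int_{\mathbb R}\Psi_n\varphi\to0$ for all $\varphi\in C_c^\infty(\mathbb R)$. So every locally uniform subsequential limit of $\Psi_n$ vanishes on $\mathbb R$, and hence on $\mathbb C$. By Montel's theorem, $\Psi_n\to0$ locally uniformly. Thus $\Psi_n'''(0)\to0$, which is the claim.

**Step 2: computing $\mathbb E\Gamma^3$.** By (15),
$$\mathbb E\Gamma^3=a^3n+3a^2\,\mathbb E[(N-n)^2\varepsilon]+3a\,\mathbb E[(N-n)v_N]+O(\sqrt n),\tag{18}$$
and both expectations on the right are $O(n)$.

In the *unit* cube, let $g(n)=\mathbb EP_n$ and $h(n)=\mathbb E\operatorname{Var}(P_n\mid N)$. Differentiating the Poisson weights, and using $\mathbb E\varepsilon=0$, gives
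$$\begin{aligned}n^{1+1/d}g'(n)&=\mathbb E[(N-n)\mu_N]=an+O(\sqrt n),\\ n^{2+1/d}g''(n)&=\mathbb E\big[((N-n)^2-N)\mu_N\big]=\mathbb E[(N-n)^2\varepsilon]+O(\sqrt n),\\ n^{1+2/d}h'(n)&=\mathbb E[(N-n)v_N].\end{aligned}$$
Put $p(n)=n^{1/d}g'(n)$ and $q(n)=n^{2/d-1}h(n)=\bar v/n$. Then $c\le q\le C$.

Steele [14] proved that $L_n/n^{1-1/d}$ converges almost surely to a constant $c_d>0$. With the variance bound in (13), this gives $g(n)\sim c_dn^{1-1/d}$. Since $g''(n)=O(n^{-1-1/d})$, difference quotients over $[n,(1+\epsilon)n]$ show that $p(n)\to(1-1/d)c_d>0$.

By Step 1, (18) becomes
$$p^3+3p^2\Big(np'-\frac pd\Big)+3p\Big(nq'+\Big(1-\frac2d\Big)q\Big)=o(1).$$
Dividing by $p$, we obtain
$$n\,\big(\tfrac32p^2+3q\big)'=\Big(\frac3d-1\Big)p^2-3\Big(1-\frac2d\Big)q+o(1).$$
For $d=2$ the right side is $p^2/2+o(1)$. For $d\ge3$ it is at most $-q+o(1)$. In both cases it eventually has a fixed sign and is bounded away from zero. Integrating against $dn/n$ shows that $\frac32p^2+3q$ is unbounded, a contradiction. ∎

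## 7. Stabilizing statistics

We state the result on the lattice, which covers the restricted and unrestricted statistics of [6] at once. Here $d\ge1$, and distances are in the sup norm.

Let $X=(X_x)_{x\in\mathbb Z^d}$ be i.i.d. A *score at $x$* is a pair $(\eta,R)$ of measurable functions of $X$, with $\eta$ real and $R\in\{0,1,\dots,\infty\}$. We require that neither changes when coordinates at distance greater than $R$ from $x$ are altered.

Let $(\eta_x,R_x)$ be the translates of a score at $0$. For each discrete cube $\Lambda$, let $(\eta_x^\Lambda,R_x^\Lambda)$, $x\in\Lambda$, be scores that equal $(\eta_x,R_x)$ whenever $R_x+2\le\operatorname{dist}(x,\Lambda^c)$. Say that $x$ *reaches* a set $A$ if its radius is at least $\operatorname{dist}(x,A)$.

**Theorem 3.** Let $p>3$ and $\beta>\max\{7d,\ 6dp/(p-3)\}$. Assume, uniformly in $\Lambda$ and $x$:

(a) $\|\eta_x^\Lambda\|_p\le C$.

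(b) $\mathbb P(R_x\ge t)+\mathbb P(R_x^\Lambda\ge t)\le C(1+t)^{-\beta}$.

(c) For some finite $A\ni0$, the conditional law of $Y=\sum_x\eta_x\mathbf 1\{R_x\ge\operatorname{dist}(x,A)\}$ given $X_{A^c}$ has, with positive probability, a nonzero absolutely continuous part.

Then $F=\sum_{x\in\Lambda}\eta_x^\Lambda$ satisfies $d_{TV}(F,Z_F)=O(|\Lambda|^{-1/2})$.

**Relation to [6].** Let $X_x$ be the marked Poisson process in the unit cube centred at $x$, and let $\Lambda$ index the cubes meeting the observation window. Let $\eta_x$ be the sum of the scores of the points in the cube. Let $R_x$ be one plus the largest of their rounded-up stabilization radii. As in the proofs of [6], each radius is taken to be determined by the configuration in the ball it defines.

The Mecke formula and Hölder's inequality give (b) from the stabilization assumption of [6], and (a) from their moment assumption of any order greater than $p$. Their non-singularity condition for a bounded set $N_0$ gives (c) for any $A$ whose cubes cover $N_0$. Indeed, $Y$ differs from their sum by a function of the points outside $N_0$, and non-singularity is preserved under coarser conditioning.

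Thus, under exponential stabilization, any moment of order greater than three removes the factor $(\log n)^{5d/2}$. The case of exactly three moments, which [6] allows, is not covered.

*Proof of Theorem 3.* Put $n=|\Lambda|$, which we may assume large. Let $A^r$ be the $r$-neighbourhood of $A$.

**A local event with a bounded density.** Let
$$Y_r=\sum_{x\in A^r}\eta_x,\qquad E_r=\{R_x\le r\text{ for all }x\in A^r\}.$$
Both $E_r$ and $Y_r\mathbf 1_{E_r}$ depend only on $X_{A^{2r}}$. Let $O_r$ be the event that no $x\notin A^r$ reaches $A$. By (b), $\mathbb P(E_r^c)+\mathbb P(O_r^c)=O(r^{d-\beta})$.

Whether $x$ reaches $A$ depends only on $X_{A^c}$. If it does not reach $A$, its score also depends only on $X_{A^c}$. So $O_r$ is determined by $X_{A^c}$, and on $O_r$ the same is true of $Y_r-Y$.

Let $a>0$ be the expected mass of the absolutely continuous part in (c). It follows that the kernel $\mathbb P(E_r,\ Y_r\in\cdot\mid X_{A^c})$ has an absolutely continuous part of expected mass at least $a-O(r^{d-\beta})$.

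Take a measurable Lebesgue decomposition of this kernel. Remove from $E_r$ the outcomes for which $Y_r$ lies in the null set carrying the singular part. Also remove those for which $|Y_r|$, or the density at $Y_r$, exceeds $B$. Finally, remove those for which the remaining event has conditional probability below $1/B$.

Choosing first $r$ and then $B$ large leaves an event $E\subset E_r$ with the following properties. It depends only on $X_{A^{2r}}$, and $\mathbb P(E)\ge a/2$. Given $X_{A^c}$ and $E$, the variable $Y_r$ is bounded by $B$ and has density at most $B^2$.

**The decomposition.** Choose at least $cn$ translates $A_u=u+A$ whose $(2r+2)$-neighbourhoods are disjoint and lie in $\Lambda$. Let $E(u)$ and $Y(u)$ be the translates of $E$ and $Y_r$. From now on, reaching refers to the radii $R_x^\Lambda$.

Let $O(u)$ be the event that no $x\in\Lambda\setminus A_u^r$ reaches $A_u$. By (b), we may suppose $r$ was chosen so that $\mathbb P(O(u)^c)\le a/4$. Let $J$ be the set of $u$ for which $E(u)\cap O(u)$ occurs. Then $\mathbb P(u\in J)\ge a/4$.

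Suppose $u\in J$, and alter $X_{A_u}$ while preserving $E(u)$. The scores at sites outside $A_u^r$ do not change. The radii at sites in $A_u^r$ remain at most $r$, so these sites reach no other $A_{u'}$. The other events $E(u')$ do not change either. Hence $J$ and $F-\sum_{u\in J}Y(u)$ are unchanged.

Let $\mathcal G$ record $J$ and all coordinates outside $\bigcup_{u\in J}A_u$. By the invariance just proved, given $\mathcal G$ the blocks $X_{A_u}$, $u\in J$, are independent, each conditioned only on $E(u)$. Put
$$U_u=\mathbf 1\{u\in J\}\,\big(Y(u)-\mathbb E[Y(u)\mid X_{A_u^c},E(u)]\big),\qquad H=F-\sum_uU_u.$$
This is a decomposition as in Lemma 2. The density bound gives $\mathbb EV\ge cn$.

**The difference estimates.** Both $U_u$ and $\mathbb E[U_u^2\mid\mathcal G]$ are products of $\mathbf 1_{O(u)}$ and a bounded function of $X_{A_u^{2r}}$.

Suppose that resampling $X_i$ changes $\mathbf 1_{O(u)}$. Then some radius $R_x^\Lambda$ is at least $\max\{|x-i|,\operatorname{dist}(x,A_u)\}$, either before or after the resampling. By (b), this has probability at most $C(1+|i-u|)^{d-\beta}$. Also, $\Delta_i\eta_x^\Lambda=0$ unless $R_x^\Lambda\ge|x-i|$.

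Write $H=\sum_{x\in\Lambda}H_x$ with $H_x=\eta_x^\Lambda-U_x$, where $U_x=0$ if $x$ is not one of the chosen $u$. Hölder's inequality gives
$$\|\Delta_iH_x\|_3\le C(1+|i-x|)^{-\gamma},\qquad\gamma=\min\Big\{\frac{\beta-d}3,\ \beta\Big(\frac13-\frac1p\Big)\Big\}>2d.$$
For $i\ne j$, it follows that
$$\|\Delta_i\Delta_jH_x\|_3\le2\min\{\|\Delta_iH_x\|_3,\|\Delta_jH_x\|_3\}\le C(1+|i-x|)^{-\gamma/2}(1+|j-x|)^{-\gamma/2}.$$
Summing these bounds,
$$\sup_i\|\Delta_iH\|_3\le C,\qquad\sum_i\|\Delta_iH\|_3+\sum_{i\ne j}\|\Delta_i\Delta_jH\|_3\le Cn.$$

Lemma 1, with any enumeration of $\mathbb Z^d$, and Hölder's inequality give $\zeta(H)\le Cn$. The same first-difference bounds hold for $V$, so $\operatorname{Var}V\le Cn$. Lemma 2 completes the proof. ∎
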